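\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\title{Nibbling Inside Expanders:\\ Optimal (and Near-Optimal) Edge Coloring in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many colors are needed to edge color a simple graph with $n$ nodes, $m$ edges and maximum degree $\Delta$ in linear time. For constant $\epsilon$, a $(1+\epsilon)\Delta$-edge coloring can be found in $O(m)$ time. Bhattacharya, Costa, Panski and Solomon [SODA'24] first showed this for $\Delta\ge\mathrm{polylog}(n)$. Reaching the bounds of K\H{o}nig and Vizing takes $O(m\log\Delta)$ time, by the algorithms of Cole, Ost and Schirra [Combinatorica'01] and Assadi et al.~[STOC'25].

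{\bf Must a linear time algorithm waste a constant fraction of its colors?}

We show that it need not. For $\Delta\ge\mathrm{polylog}(n)$, we give a randomized $O(m)$ time algorithm that uses exactly $\Delta$ colors on bipartite graphs, and $\Delta+2$ colors on general graphs. The first result is optimal in both colors and time, and the second is one color above Vizing's bound. For unrestricted $\Delta$, both colorings can be found in $O(m\log\log n)$ time.

The algorithm splits the graph into expanders, colors the few edges between them in a balanced and pseudorandom way, and completes the color classes inside the expanders in constant time per edge.
\end{abstract}

\section{Introduction}

Let $G$ be a simple graph with $n$ nodes, $m$ edges and maximum degree $\Delta$. A proper edge coloring of $G$ needs at least $\Delta$ colors. K\H{o}nig~\cite{Kon} proved that $\Delta$ colors suffice if $G$ is bipartite, and Vizing~\cite{Viz} proved that $\Delta+1$ colors always suffice. The fastest known algorithms for these two theorems run in $O(m\log\Delta)$ time. For bipartite graphs this bound dates from 2001~\cite{COS}, and for general graphs it is a recent breakthrough~\cite{ABB}.

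A second line of work insists on linear time and spends more colors. Bhattacharya, Costa, Panski and Solomon~\cite{BCPS} compute a $(1+\epsilon)\Delta$-edge coloring in $O(m\log(1/\epsilon)/\epsilon^2)$ time when $\Delta\ge(\log n/\epsilon)^{\mathrm{poly}(1/\epsilon)}$, and they maintain one dynamically in $\mathrm{poly}(1/\epsilon)$ update time. The dependence of the degree bound on $n$ was removed by Bernshteyn and Dhawan~\cite{BD} in the static setting, and by Ghaffari and Peng~\cite{GP} in the dynamic one. Assadi~\cite{Ass} reduced the expected static time to $O(m\log(1/\epsilon))$ for $\epsilon=\omega(\log n/\Delta)$. All these static bounds become superlinear as $\epsilon\to0$. Bernshteyn and Dhawan ask which palette sizes can be reached in $O(m)$ time. To our knowledge, even $\Delta+o(\Delta)$ was open, and even for bipartite graphs.

\begin{center}
\fbox{\parbox{0.9\linewidth}{Is there an $O(m)$ time edge coloring algorithm that comes within an additive constant of the optimal number of colors? Can bipartite graphs be colored optimally in $O(m)$ time?}}
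\end{center}

\noindent We answer both questions positively once $\Delta$ exceeds a fixed power of $\log n$.

\subsection{Perspective: The Quest for Linear Time}

The logarithmic overhead has several sources, and a linear time algorithm has to avoid all of them.

\medskip\noindent (I) The algorithms of~\cite{COS,ABB} repeatedly halve the degree using Euler tours~\cite{Gab}. There are $\log\Delta$ levels, and each level reads every edge.

\medskip\noindent (II) Algorithms based on random walks~\cite{GKK10,Ass} grow one color class at a time. When a $\delta$ fraction of the nodes is unmatched, finding one of them takes about $1/\delta$ steps. Every halving of $\delta$ therefore costs as much as the first one.

\medskip\noindent (III) Exactness is a global constraint. Consider a nearly isolated part of a regular bipartite graph whose two sides differ in size by $t$. Every color must leave this part exactly $t$ more times from the larger side than from the smaller one. Independent local choices do not achieve this.

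\subsection{Our Results}

Let $\Delta^\star:=\lceil\log_2 n\rceil^{C}$, where $C$ is a sufficiently large absolute constant.

\begin{thm}\label{thm:bip}
Given a simple bipartite graph with $\Delta\ge\Delta^\star$, we can compute a $\Delta$-edge coloring in $O(m)$ time w.h.p.
\end{thm}

\begin{thm}\label{thm:gen}
Given a simple graph with $\Delta\ge\Delta^\star$, we can compute a $(\Delta+2)$-edge coloring in $O(m)$ time w.h.p.
\end{thm}

For $\Delta<\Delta^\star$ we can run the $O(m\log\Delta)$ time algorithms, which gives the following.

\begin{cor}
For every $\Delta$, both colorings can be computed w.h.p.\ in time
$$O\left(\min\left\{m\log\log n,\ m+n\log^{O(1)}n\right\}\right).$$
\end{cor}

For example, a simple regular bipartite graph of degree at least $\Delta^\star$ can be decomposed into perfect matchings in $O(n)$ amortized time per matching. Also, a Latin rectangle with $n$ columns can be completed to a Latin square in optimal $O(n^2)$ time.

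\subsection{Our Technique}

Known algorithms are fast enough on any subgraph with $m/\log n$ edges. We arrange for all the global constraints to lie in subgraphs of about this size.

\para{Pieces and cross edges.} We first find node-disjoint expanders, called \emph{pieces}, that leave out only a $1/\mathrm{polylog}(n)$ fraction of the relevant edges. We color the left-out \emph{cross edges} with a known algorithm. Each color must then be completed by a perfect matching on the nodes of each piece that it still misses. For this to be possible, these nodes must be balanced between the two sides of a bipartite piece, and they must be well spread.

We get both properties from a random mixing process. It pairs up the colors and flips their alternating paths in groups. Each group is balanced at the pieces it passes through, and has only $O(1)$ endpoints in any one piece. The first feature deals with barrier (III). The second gives matrix concentration inside every piece, even though distant pieces may be strongly correlated.

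\para{Matching in constant time per edge.} Inside a piece we split the nodes into random layers of geometrically decreasing sizes. In round $i$, the unmatched nodes of the earlier layers propose to neighbors in layer $i$. That layer is still untouched, so we never search for a rare unmatched node. This avoids barrier (II), and the cost of the rounds decreases geometrically. After $O(\log\log n)$ rounds, a small reserved layer absorbs the remaining nodes.

We repeat this until only $O(\Delta/\log n)$ colors are left, and finish with a known algorithm. In general graphs, parity can force a node of degree $\Delta$ to miss one of the earlier colors. We make sure this happens at most once per node, which costs one extra color.

\para{Relation to earlier ideas.} Random partial coloring in rounds is the nibble method, used for edge coloring in~\cite{DGP,BCPS}. Pushing leftovers into ever smaller random sets comes from iterative absorption~\cite{BKLO}, and Ferber and Jain~\cite{FJ} combine nibbling and absorption to factorize pseudorandom graphs. Regular graphs are decomposed into well-connected parts in~\cite{GKK09,KLOS}, and~\cite{KLOS} balances the bipartite parts using the edges between parts. Our mixing process combines Euler partitions~\cite{Gab}, swap rounding~\cite{CVZ} and load balancing by random matchings~\cite{GM}. Our trimming routine is a variant of that of Saranurak and Wang~\cite{SW}, and expander decompositions are computed from samples in~\cite{FKM}. The use of expansion to bound augmenting paths follows~\cite{Mot}.

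\subsection{Remark on the Last Color and the Lower Bound on $\Delta$}

We do not reach $\Delta+1$ colors on general graphs. Our last step receives a graph of maximum degree $q$ when $q$ of the $\Delta+1$ colors are left, and Vizing's theorem then needs $q+1$. We need $\Delta\ge\Delta^\star$ because all sampling errors must be smaller than the spectral gap of the pieces, which is $1/\mathrm{polylog}(n)$. The exponent $C$ is large, and we have not tried to optimize it. Saving the last color, and reaching linear time for smaller $\Delta$, remain open.

\section{Overview of our Algorithm}

This section describes the algorithm, states its four main lemmas, and derives Theorems~\ref{thm:bip} and~\ref{thm:gen} from them. The lemmas are proved in Appendices~\ref{app:pieces}--\ref{app:stage}. Appendix~\ref{app:conc} lists the probabilistic tools.

\para{Notations.} We work on a RAM with $O(\log n)$-bit words. We assume that $G$ has no isolated nodes and that $n$ is sufficiently large. Let $L:=\lceil\log_2n\rceil$. ``W.h.p.'' means with probability at least $1-n^{-c}$ for any fixed $c$, on which hidden constants may depend. We take union bounds over polynomially many events without comment.

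A quantity is \emph{negligible} if it is at most $L^{\alpha}\Delta^{-\beta}$, for absolute constants $\alpha,\beta>0$ that do not depend on $C$. The symbol $\nu$ denotes a negligible quantity that may change from line to line, and $x\approx y$ means $x=(1\pm\nu)y$. We choose $C$ last, so $\nu$ is smaller than every fixed power of $1/L$ that we use. Fix a prime $k\in[\Delta^{1/100},2\Delta^{1/100}]$. We write $s_j(M)$ for the $j$th largest singular value of a matrix $M$, and $\|M\|:=s_1(M)$.

We prove both theorems together. In the \emph{bipartite case} (Theorem~\ref{thm:bip}) let $q_0:=\Delta$. In the \emph{general case} (Theorem~\ref{thm:gen}) let $q_0:=\Delta+1$. We use the known algorithms in the following form.\footnote{Whenever we call a known randomized algorithm, we pad its input with $\lceil\sqrt m\rceil$ isolated edges, so that its failure probability is polynomially small in $n$.}

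\begin{thm}[\cite{COS,ABB}]\label{thm:known}
A bipartite multigraph with $m'\le\mathrm{poly}(n)$ edges and maximum degree at most $d$ can be $d$-edge colored in $O(m'L)$ time. A simple graph with these parameters can be $(d+1)$-edge colored in $O(m'L)$ time w.h.p.
\end{thm}

\subsection{The Pieces}

Call a node \emph{big} if its degree exceeds $\Delta/4$. There are at most $8m/\Delta$ big nodes. We \emph{set aside} the edges with no big endpoint, and from now on $G$ denotes the remaining graph.

A node is \emph{light} if its degree is at most $\Delta/L^{20}$. Let $r_v$ be the number of light neighbors of $v$, and call $v$ \emph{rich} if $r_v>\Delta/L^{10}$. Only big nodes have light neighbors. The edges between rich and light nodes are \emph{deferred}. Let $G'$ be $G$ without the deferred edges, and let $G_1$ be $G$ without the light nodes. Then $G'$ has at most $8m/L^{10}$ edges outside $G_1$, and at most $\Delta/L^{10}$ of them meet any one node. A node $v$ is \emph{full} if $\deg_{G'}(v)\ge(1-L^{-5})\Delta$, and \emph{flexible} otherwise.

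\begin{lem}\label{lem:pieces}
Let $\phi:=10^{-6}L^{-30}$. In $O(m)$ time we can w.h.p.\ find node-disjoint subgraphs of $G_1$, called pieces, with the following properties. Here $d_v$ is the degree of $v$ in its piece.
\begin{enumerate}
\item[(P1)] All but $O(m/L^3)$ edges of $G'$ lie in pieces.
\item[(P2)] Every node $v$ of a piece has $d_v\ge\max\{\deg_{G_1}(v),\Delta/L^{30}\}/21$.
\item[(P3)] Let $M$ be the matrix with entry $1/\sqrt{d_ud_v}$ for each edge $uv$ of a piece, and $0$ elsewhere. Then $s_3(M)\le1-\phi$ if the piece is bipartite, and $s_2(M)\le1-\phi$ otherwise.
\item[(P4)] Every piece $W$ is loose or tight. It is \emph{loose} if it has at least $k^3$ flexible nodes. It is \emph{tight} if all its nodes are full and $\sum_{v\in W}(\Delta-d_v)\le\Delta|W|/L^2$.
\end{enumerate}
\end{lem}

By (P3), pieces are connected. We name the sides of a bipartite piece $W^+$ and $W^-$, so that $W^+$ contains at least half of its flexible nodes. For a non-bipartite piece we set $W^+:=W$.

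\subsection{The Cross Graph}

The \emph{cross graph} $X$ consists of the edges of $G'$ outside the pieces, together with some \emph{dummy} edges. At each full node $v$ of a piece we attach dummy edges to new leaves, until $\deg_X(v)+d_v$ equals $\Delta$ if the piece is tight, or $q_0$ if it is loose. The graph $X$ is simple, has maximum degree at most $\Delta$, and has $O(m/L^3)$ edges.

Given a proper coloring of $X$, let $\xi_c(v):=1$ if no edge of $X$ at $v$ has color $c$, and $\xi_c(v):=0$ otherwise. The \emph{imbalance} of color $c$ at a bipartite piece $W$ is
$$b_c(W):=\sum_{\text{full }v\in W^+}\xi_c(v)-\sum_{\text{full }v\in W^-}\xi_c(v).$$

\begin{lem}\label{lem:init}
In $O(m)$ time we can w.h.p.\ properly color $X$ with $q_0$ colors. In the bipartite case we can also ensure that $b_c(W)=0$ for all colors $c$ and tight pieces $W$.
\end{lem}

The algorithm keeps a set $Q$ of $q\ge\Delta/L$ \emph{live} colors, which initially contains all $q_0$ colors. The other colors are \emph{retired}. An edge of $X$ is live if its color is. Let $x_v$ be the number of live edges at $v$, and let $a_v:=1-x_v/q$. Thus $a_v$ is the average of $\xi_c(v)$ over $c\in Q$. Let $\bar b(W)$ be the average of $b_c(W)$ over $c\in Q$. Properly recoloring the live edges with live colors changes neither $a_v$ nor $\bar b(W)$.

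\begin{lem}\label{lem:mix}
A procedure \textsc{Mix} properly recolors the live edges with live colors in $O(q+m/L^2)$ time, with the following guarantees.
\begin{enumerate}
\item[(a)] In the bipartite case, the imbalances at tight pieces remain $0$.
\item[(b)] W.h.p., every bipartite piece $W$ satisfies $|b_c(W)-\bar b(W)|=O(L)$ for all $c\in Q$, and $\sum_{c\in Q}(b_c(W)-\bar b(W))^2\le2.1q$.
\item[(c)] Fix a live color $c$, a set $Y$ that lies in one piece or consists of light nodes, and symmetric matrices $(\Phi_v)_{v\in Y}$ of a common dimension at most $n$. Then w.h.p.
$$\Big\|\sum_{v\in Y}(\xi_c(v)-a_v)\Phi_v\Big\|\le L^2\Big\|\sum_{v\in Y}\Phi_v^2\Big\|^{1/2}.$$
\end{enumerate}
\end{lem}

\subsection{The Stages}

A \emph{stage} calls \textsc{Mix}, selects a constant fraction of the live colors, extends each of them by a matching inside the pieces, and retires them. Let $y_v$ be the number of uncolored piece edges at $v$, and let $\kappa:=10^{-5}$.

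\begin{lem}\label{lem:stage}
After $O(m)$ preprocessing, we can run stages for as long as $q\ge2\Delta/L$, so that the following holds w.h.p. A stage that starts with $q$ live colors retires between $\kappa q/2$ and $\kappa q$ of them, keeps the coloring proper, and takes $O(mq/\Delta+m/L^2)$ time. Initially and after every stage:
\begin{enumerate}
\item[(I1)] Every node has $x_v=\deg_X(v)\,q/q_0\pm\nu\Delta$, and this remains true if dummy edges are not counted on either side. Every node of a piece has $y_v\approx d_vq/q_0$.
\item[(I2)] Every full node of a piece has $x_v+y_v\in\{q-1,q\}$, with $x_v+y_v=q$ if the piece is loose.
\end{enumerate}
\end{lem}

\subsection{The Final Algorithm}

\begin{enumerate}
\item Compute the pieces, and color $X$ by Lemma~\ref{lem:init}.
\item Run stages until $q<2\Delta/L$. Then delete the dummy edges and uncolor the live edges.
\item For each retired color $c$ in turn, scan the rich nodes. If $v$ has no edge of color $c$ and has more than $r_v/(2L)$ uncolored deferred edges, sample among these edges until finding one whose light endpoint misses $c$. Give that edge the color $c$.
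\item Color the uncolored edges of $G$ by Theorem~\ref{thm:known}, using no retired color.
\item For each edge that was set aside, sample colors until finding one that is free at both endpoints.
\end{enumerate}

\begin{proof}[Proof of Theorems~\ref{thm:bip} and~\ref{thm:gen}]
There are $O(\log L)$ stages and $q$ decreases geometrically, so Steps 1 and 2 take $O(m)$ time. From now on $q\in[\Delta/L,2\Delta/L]$ is the final number of live colors.

\para{Step 3.} Fix a retired color $c$. We claim that w.h.p.\ every rich node $u$ always has at most $r_u/(4L)$ light neighbors that use $c$. Apply Lemma~\ref{lem:mix}(c) to the light neighbors of $u$, with $\Phi_v=1$, in the stage that retired $c$. It shows that at most $r_u/L^{19}+L^2\sqrt\Delta\le r_u/(8L)$ of them use $c$ on a cross edge.

While the claim holds, each sample succeeds with probability at least $1/2$, and a rich node $v$ chooses any given light neighbor with probability at most $4L/r_v\le4L^{11}/\Delta$. Light nodes have degree at most $\Delta/L^{20}$. So the conditional probabilities of choosing a light neighbor of $u$ sum to at most $4r_u/L^9$. By Proposition~\ref{prop:freedman}, w.h.p.\ at most $r_u/(8L)$ of them are chosen, which proves the claim. Step 3 therefore takes $O(\Delta\cdot m/\Delta)=O(m)$ time w.h.p.

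\para{Step 4.} We show that every node $v$ has at most $q$ uncolored edges. A light node has degree at most $q$. Suppose that $v$ is neither light nor rich, so it has no deferred edges. If $v$ lies in no piece, it has $x_v\le q$ uncolored edges. If it is a full node of a piece, we use (I2). If it is a flexible node of a piece, (I1) gives the bound $(1-L^{-5})q+\nu\Delta\le q$.

Now let $v$ be rich. If it uses every retired color, it has at most $\Delta-(q_0-q)\le q$ uncolored edges. Otherwise at most $r_v/(2L)$ of its deferred edges are uncolored. By (I1), it then has at most
$$(\Delta-r_v)\frac q{q_0}+\nu\Delta+\frac{r_v}{2L}\le q-\frac{r_v}{3L}+\nu\Delta\le q$$
uncolored edges.

Every edge of $G$ has a big endpoint, so at most $8mq/\Delta=O(m/L)$ edges are uncolored. Step 4 thus takes $O(m)$ time. It uses $q$ colors in the bipartite case and $q+1$ in the general case. Adding the $q_0-q$ retired colors gives $\Delta$ and $\Delta+2$ colors respectively.

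\para{Step 5.} At most $\Delta/2$ colors are used next to an edge that was set aside, so each sample succeeds with probability at least $1/2$. We store the used (node, color) pairs in the constant time dictionary of~\cite{DM}, as in~\cite{BCPS}. The step then takes $O(m)$ time w.h.p.
\end{proof}

\appendix

\section{Computing the Pieces (Full Version)}\label{app:pieces}

This appendix proves Lemma~\ref{lem:pieces}. A standard expander decomposition falls short in three ways: it takes superlinear time, a node may keep few of its edges, and a cluster may be nearly but not exactly bipartite.

We write $e(S,S')$ for the number of ordered adjacent pairs in $S\times S'$, $\partial(S)$ for the number of edges leaving $S$, and $\vol(S)$ for the sum of the degrees in $S$. The \emph{conductance} of a graph is the minimum of $\partial(S)/\min\{\vol(S),\vol(\bar S)\}$ over its cuts. The \emph{cover} $\hat F$ of a graph $F$ is $F$ itself if $F$ is bipartite. Otherwise it has two copies $v^+,v^-$ of each node, and two lifts $u^+v^-,u^-v^+$ of each edge $uv$. Copies inherit all node weights.

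\begin{thm}[{\cite[Theorem 1.2]{SW}}]\label{thm:sw}
Given a graph with $m'$ edges and a parameter $\psi$, in $O(m'\log^4m'/\psi)$ time we can w.h.p.\ partition its nodes into clusters with the following properties. There are $O(\psi m'\log^3m')$ edges between clusters. Every cluster $U$ and every $S\subseteq U$ satisfy $e(S,U\setminus S)\ge\psi\min\{\vol(S),\vol(U\setminus S)\}$, where volumes are measured in the whole graph.
\end{thm}

\subsection{Trimming}

\begin{lem}\label{lem:trim}
Let $F=(V,E)$ have integer node weights with $\max\{1,\deg_F(v)\}\le w(v)\le n$, and let $|V|\le n$. Let $1/\gamma$ be an integer, and give each node a charge $g(v)\ge0$ that is a multiple of $\gamma$. Suppose that
\begin{equation}\label{eq:hyp}
\partial_{\hat F}(S)+g(S)\ge2\gamma w(S)
\end{equation}
for every node set $S$ of $\hat F$ with at most half of the total weight. In $O(|V|+|E|+g(V)L/\gamma^3)$ time we can find $P\subseteq V$ such that:
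\begin{enumerate}
\item[(i)] $w(P)\le2g(V)/\gamma$ and $\partial_F(P)\le g(V)$;
\item[(ii)] every $v\notin P$ has $\deg_{F-P}(v)\ge(\deg_F(v)+g(v)-\gamma w(v))/2$;
\item[(iii)] deleting the copies of $P$ from $\hat F$ leaves a graph of conductance at least $\gamma/2$.
\end{enumerate}
\end{lem}

\begin{proof}
We run push-relabel on $F$ with unit edge capacities. We start with $P=\varnothing$, zero flow and all heights $0$. Let $V':=V\setminus P$. The \emph{mass} $\mu(v)$ is $g(v)$ plus the net flow into $v$. Every edge from $P$ to $V'$ will carry one unit into $V'$.

While some $v\in V'$ has $\mu(v)>\gamma w(v)$, we push $\gamma$ units from $v$ along an unsaturated edge to a neighbor in $V'$ one level lower. If there is no such edge, we raise $v$ by one level. So masses are nonnegative, nodes of positive height have $\mu(v)\ge\gamma w(v)$, and edges that descend at least two levels are saturated downward.

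Let $h=\Theta(L/\gamma)$ be large enough. Whenever a node reaches height $h$, we cut as follows. Let $V_j$ be the set of nodes of $V'$ with height at least $j$. The total weight is at most $n^2$, so some $j\in[1,h]$ has $w(V_{j-1})\le(1+\gamma/4)w(V_j)$. Unsaturated edges from $V_j$ to $V'\setminus V_j$ end at height $j-1$, so there are at most $\gamma w(V_j)/4$ of them. We saturate them and move $V_j$ into $P$. This removes mass at least $\gamma w(V_j)$ from $V'$, and adds at most $\gamma w(V_j)/2$.

Hence $g(V')+\partial_F(P)=\mu(V')\le g(V)-\gamma w(P)/2$ at all times, which gives (i). The nodes that ever rise have total weight $O(g(V)/\gamma)$. At each height, a node scans its edges once and pushes at most $2/\gamma$ times along each. A cut is located in $O(h)$ time from the weights of the levels. This gives the time bound.

At the end, every $S\subseteq V'$ has $\mu(S)\le\gamma w(S)$, and therefore
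\begin{equation}\label{eq:cert}
g(S)+e(S,P)\le e(S,V'\setminus S)+\gamma w(S).
\end{equation}
Taking $S=\{v\}$ gives (ii). The flow lifts to $\hat F$, so (\ref{eq:cert}) holds there too. Combining it with (\ref{eq:hyp}) shows that the lighter side $S$ of any cut in the trimmed cover has at least $\gamma w(S)/2$ outgoing edges. Since weights bound degrees from above, (iii) follows.
\end{proof}

\subsection{Decomposing a Sample}

For each node of $G_1$ let $\omega_v:=\max\{\deg_{G_1}(v),\lceil\Delta/L^{30}\rceil\}$. There are at most $2mL^{20}/\Delta$ such nodes, so $\sum_v(\omega_v-\deg_{G_1}(v))=O(m/L^{10})$. Let $J$ contain each edge of $G_1$ independently with probability $r:=\Delta^{-1/2}$. Apply Proposition~\ref{prop:freedman} to the matrix with entries $(\one[uv\in J]/r-1)/\sqrt{\omega_u\omega_v}$ for $uv\in G_1$. Its increments and its variance are at most $L^{30}/\sqrt\Delta$, so w.h.p.\ its norm is negligible. Thus, for all node sets $S,S'$,
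\begin{equation}\label{eq:sample}
|e_J(S,S')/r-e_{G_1}(S,S')|\le\nu\sqrt{\omega(S)\,\omega(S')}.
\end{equation}

Let $\psi:=L^{-15}$. We call the following recursive procedure on $F=J$.
\begin{enumerate}
\item While some node $v$ has $\deg_F(v)<r\omega_v/4$, delete it. Stop if nothing is left.
\item Apply Theorem~\ref{thm:sw} to $\hat F$. Put two nodes of $F$ in the same \emph{class} if their copies occupy the same set of clusters. Call a class \emph{pure} if this set is a single cluster.
\item Suppose that a pure class $A$ has at least $7/8$ of the volume of $F$. Apply Lemma~\ref{lem:trim} with $w=\deg_F$ and $\gamma=\psi/4$, with charges $g=2\gamma w$ outside $A$ and $g=0$ on $A$. Output $F-P$ and recurse on $F[P]$.
\item Otherwise, delete every edge that has a lift between two clusters, and recurse on each class.
\end{enumerate}
All calls at one depth share a single application of Theorem~\ref{thm:sw}, made on the disjoint union of their covers.

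\begin{lem}\label{lem:split}
W.h.p.\ the procedure takes $O(m)$ time, and its outputs contain all but $O(rm/L^{10})$ edges of $J$. Each output $J'$ has $\deg_{J'}(v)\ge r\omega_v/9$ at all its nodes, and its cover has conductance at least $\psi/8$. If $J'$ is bipartite, it contains all edges of $J$ between its sides. Otherwise it is an induced subgraph of $J$.
\end{lem}

\begin{proof}
We first check (\ref{eq:hyp}) in Step 3. Let $U$ be the cluster of $A$, and let $S$ have at most half of the volume of $\hat F$. Then $\vol(U\setminus S)\ge\vol(S)/2$, so $\partial(S)\ge2\gamma\vol(S\cap U)$. Also $g(S)\ge2\gamma\vol(S\setminus U)$. So Lemma~\ref{lem:trim} applies. It gives the bounds on degrees and conductance, and shows that $P$ has at most half of the volume. If $F$ is not bipartite then neither is $F-P$, because its double cover is connected.

In Step 4, surviving edges stay within classes, and a pure class keeps all its edges. A class with two clusters $U,U'$ keeps exactly the edges between $\{v:v^+\in U\}$ and $\{v:v^+\in U'\}$, so it becomes bipartite. This proves the last two claims. It also shows that along any branch of the recursion, the volume shrinks by a factor of $7/8$ in all calls but one. The depth is thus $O(L)$, and the time is $rmL^{O(1)}=O(m)$.

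Steps 3 and 4 discard $N=O(\psi L^4rm)$ edges in total. Suppose that Step 1 discards $N'$ edges. Let $\delta_v:=\max\{0,r\omega_v-\deg_J(v)\}$, so that $\sum_v\delta_v=O(rm/L^{10})$ by (\ref{eq:sample}). When Step 1 deletes $v$, the number of edges that $v$ has already lost, plus $\delta_v$, is at least three times its current degree. Hence $3N'\le2(N+N')+\sum_v\delta_v$, and so $N+N'=O(rm/L^{10})$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:pieces}}

Consider an output $J'$ with node set $W$. If $J'$ is bipartite, let $F$ consist of the edges of $G_1$ between its sides. Otherwise let $F:=G_1[W]$. Define $g(v):=\max\{0,\lceil\deg_{J'}(v)/r\rceil-\deg_F(v)\}$. Applying (\ref{eq:sample}) to the nodes of positive charge, one side at a time if $J'$ is bipartite, gives $g(W)\le\nu\,\omega(W)$.

Let $S$ be a node set of $\hat F$ with at most half of the $\omega$-weight. We have $\partial(S)=\vol(S)-e(S,S)$. The charges make up for any loss in the first term, and (\ref{eq:sample}) controls the second. Hence
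$$\partial_{\hat F}(S)+g(S)\ge\partial_{\hat J'}(S)/r-\nu\,\omega(S)\ge(\psi/72-\nu)\,\omega(S).$$
So we can apply Lemma~\ref{lem:trim} to $F$ with $w=\omega$ and $\gamma=\psi/160$. Because the charges are negligible, this takes $O(\omega(W))$ time and removes at most $\nu\,\omega(W)$ edges.

The resulting graph has degrees at least $\omega_v/20$, and its cover has conductance at least $\psi/320$. By Cheeger's inequality, the second normalized adjacency eigenvalue of the cover is at most $1-(\psi/320)^2/2\le1-2\phi$. The spectrum of a bipartite graph is symmetric, and the spectrum of a double cover consists of the eigenvalues of the base graph and their negatives. So (P3) holds with $2\phi$ in place of $\phi$. By (\ref{eq:sample}) and Lemma~\ref{lem:split}, these graphs contain all but $O(m/L^{10})$ edges of $G'$.

It remains to ensure (P4). If one of these graphs has fewer than $k^3$ flexible nodes, we delete those nodes. This removes a negligible fraction of the edges and changes each remaining degree by a factor $1\pm\nu$. Passing to a submatrix does not increase singular values, so (P2) and (P3) hold. The sum of $\Delta-d_v$ over all full nodes of all these graphs is $O(m/L^5)$. The graphs that are now neither loose nor tight therefore have $O(m/L^3)$ edges in total, and we discard them. \qed

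\section{Coloring the Cross Graph (Full Version)}\label{app:mix}

\subsection{Proof of Lemma~\ref{lem:init}}

In the general case we apply Theorem~\ref{thm:known} to $X$. In the bipartite case, consider a tight piece $W$, and let $x^\pm$ be the total $X$-degree of $W^\pm$. Both sides have the same sum of the $d_v$, so $x^+-x^-=\Delta(|W^+|-|W^-|)$.

Greedily merge the nodes of each side into $O(1+x^\pm/\Delta)$ supernodes of $X$-degree at most $\Delta$. Add empty supernodes to one side, until the numbers $n^\pm$ of supernodes satisfy $n^+-n^-=|W^+|-|W^-|$. Then $\Delta n^+-x^+=\Delta n^--x^-$. So we can add filler edges between the two sides until every supernode has degree exactly $\Delta$.

There are $O(m/\Delta^2)$ tight pieces, so the resulting bipartite multigraph has $O(m/L^3)$ edges. We color it with $\Delta$ colors by Theorem~\ref{thm:known}. Every color meets every supernode, and a filler edge meets one supernode on each side. Hence every color appears on edges of $X$ exactly $n^+-n^-$ more times at $W^+$ than at $W^-$. This says that $b_c(W)=0$. \qed

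\subsection{The Procedure \textsc{Mix}}

The procedure runs $2N$ rounds, where $N=\Theta(L)$ is large enough. Each round pairs up the live colors uniformly at random, leaving one unpaired if $q$ is odd. Each pair $c,c'$ is processed as follows.

The edges of $X$ with these two colors form paths and cycles. We leave the cycles alone. Each path has two proper colorings by $c,c'$, and \emph{flipping} it switches between them. An end of a path at a full node of a bipartite piece $W$ contributes $+1$ or $-1$ to $b_c(W)-b_{c'}(W)$. We call this its \emph{sign}. Nothing else contributes to the difference, and flipping a path reverses the signs of its ends.

Form an auxiliary multigraph whose edges are the paths. All ends at full nodes of the same bipartite piece share one auxiliary node. Every other end gets a private node. Take an Euler partition of this multigraph into trails. In a component with nodes of odd degree, each such node is an endpoint of exactly one trail, and no other node is an endpoint. Every other component is a single closed tour, which we view as a trail whose two endpoints coincide.

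Walk along each trail, and color its paths so that at every interior visit to a node, the arriving and departing ends have opposite signs. Label the visit by the node and the arriving sign. Whenever a label repeats on the current trail, cut out the closed subtrail between the two visits and declare it a \emph{group}. The two visits have the same signs, so the ends still cancel in pairs, both in the group and in the remaining trail. What finally remains of the trail is also a group. Now flip each group as a whole, independently with probability $1/2$.

By construction, the following two facts hold.
\begin{enumerate}
\item[(F1)] Afterwards $|b_c(W)-b_{c'}(W)|\le2$ for every bipartite piece $W$, because only the endpoints of trails contribute. The sum $b_c(W)+b_{c'}(W)$ is unchanged.
\item[(F2)] A group has at most six path ends in any one piece, and at most two at light nodes. Indeed, it has at most two endpoints and at most two interior visits to each auxiliary node.
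\end{enumerate}
A round takes $O(1+|E(X)|)$ time, since we need to draw partners only for the colors that appear on $X$. This gives the time bound in Lemma~\ref{lem:mix}.

\subsection{Proof of Lemma~\ref{lem:mix}}

\para{Part (a).} Exchanging the names of the sides of a piece only negates its signs. So we may assume that all the sets $W^+$ lie on the same side of $G$. The ends of an odd path lie on opposite sides and miss the same color. The ends of an even path lie on the same side and miss different colors. In both cases the two signs are opposite. Hence the two endpoints of a closed tour cancel. If $b_c(W)=b_{c'}(W)=0$ before a round, then the auxiliary node of $W$ has even degree, so it can be an endpoint only of a closed tour. Both imbalances therefore remain $0$.

\para{Part (b).} Let $A_t$ be the orthogonal projection of $\mathbb R^Q$ that averages each pair of round $t$. Let $\beta$ be a fixed vector with sum zero. The product of two distinct random coordinates of $\beta$ has nonpositive mean, so
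\begin{equation}\label{eq:contract}
\mathbb E\|A_t\beta\|_2^2\le\Big(\frac12+\frac1{2q}\Big)\|\beta\|_2^2.
\end{equation}
By Markov's inequality, a product of $N$ or more of these independent projections w.h.p.\ shrinks $\beta$ by a factor of $n^{3}$.

Let $\beta^t$ be the vector $(b_c(W)-\bar b(W))_{c\in Q}$ after round $t$. By (F1), $\beta^t=A_t\beta^{t-1}+\zeta^t$, where $\|\zeta^t\|_\infty\le1$ and $A_t\zeta^t=0$. Averaging does not increase the maximum norm. So w.h.p.\ $\|\beta^t\|_\infty\le1+2N=O(L)$ for all $t\ge N$.

For $t>N$, exchanging two colors in the pairing changes $\|A_t\beta^{t-1}\|_2^2$ by $O(L^2)$. By (\ref{eq:contract}) and Proposition~\ref{prop:perm}, w.h.p.
$$\|\beta^t\|_2^2=\|A_t\beta^{t-1}\|_2^2+\|\zeta^t\|_2^2\le\tfrac12\|\beta^{t-1}\|_2^2+1.01q.$$
Iterating over the last $N$ rounds gives $\|\beta^{2N}\|_2^2\le2.1q$.

\para{Part (c).} Let $\Lambda:=\|\sum_v\Phi_v^2\|^{1/2}$, so that $\|\Phi_v\|\le\Lambda$ for all $v$. Condition on all the pairings. Let $\xi^t(v)\in\{0,1\}^Q$ be the vector of missing colors at $v$ after round $t$. Define the probability vectors $\alpha^t:=A_{t+1}\cdots A_{2N}\one_{\{c\}}$. Telescoping gives
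$$\xi_c^{2N}(v)=\langle\alpha^0,\xi^0(v)\rangle+\sum_{t=1}^{2N}\big\langle\alpha^t,\ \xi^t(v)-A_t\xi^{t-1}(v)\big\rangle.$$
By (\ref{eq:contract}), the first term is w.h.p.\ $a_v\pm n^{-2}$. After we multiply by $\Phi_v$ and sum over $Y$, this error contributes at most $\Lambda$.

The remaining terms form a matrix martingale, with one step for the coin of each group. On a pair $c',c''$ of round $t$, the vector $\xi^t(v)-A_t\xi^{t-1}(v)$ vanishes unless $v$ is the end of a path. In that case it equals $\pm(\frac12,-\frac12)$ according to the coin. The increment of a group is therefore
$$\pm\tfrac12(\alpha^t_{c'}-\alpha^t_{c''})\sum_v\pm\Phi_v,$$
where $v$ ranges over the at most six ends of the group in $Y$, by (F2). This increment has norm at most $3\Lambda$. Its square is at most $\frac32(\alpha^t_{c'}-\alpha^t_{c''})^2\sum_v\Phi_v^2$ in the semidefinite order, with the same range of $v$.

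For each pair, a node is the end of at most one path. Also, the sum of $(\alpha^t_{c'}-\alpha^t_{c''})^2$ over the pairs of a round is at most $1$. So the total variance is at most $3N\Lambda^2$. By Proposition~\ref{prop:freedman}, the martingale w.h.p.\ has norm $O(L\Lambda)$. \qed

\section{Implementing a Stage (Full Version)}\label{app:stage}

This appendix proves Lemma~\ref{lem:stage} by induction on the stages. Properties (I1) and (I2) hold initially. We describe one stage, assuming that all earlier stages behaved as claimed.

\subsection{Reserves, Batches and Layers}

Before the first stage we create one \emph{reserve} for each of the $O(\log L)$ possible stages. Each piece edge independently joins at most one reserve, and joins each with probability $L^{-2}$. Let $R$ be the reserve of the current stage. Let $H$ consist of the uncolored piece edges that lie neither in $R$ nor in a later reserve. Apart from \textsc{Mix}, the stage colors only edges of $H\cup R$. By (I1) and Chernoff bounds,
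\begin{equation}\label{eq:deg}
\deg_F(v)\approx\tau_Fd_v\qquad\text{for }F\in\{H,R\}.
\end{equation}
Here $\tau_R:=L^{-2}$ and $\tau_H:=q/q_0-j/L^2\ge q/(2q_0)$, where $j$ counts the current and later reserves. Let $z_v:=d_v/q_0\ge L^{-31}$. By (P2), nodes of pieces have $\deg_X(v)\le\frac{21}{22}q_0$, so (I1) gives $a_v\ge1/30$.

\para{Parameters.} Let
$$p_*:=\phi^3/L^6,\qquad K:=L^2/\phi^2,\qquad\sigma:=1-\ee^{-1}+\ee^{-2},\qquad\varrho:=\sigma+\ee^{-2}<0.905.$$
Let $T=O(\log L)$ be the least integer with $\varrho^T\le p_*\phi/L^3$. Put $o_i:=p_0\varrho^{i-1}$ for $1\le i\le T+1$, and $p_i:=o_i/\ee$ for $1\le i\le T$. We choose $p_0$ so that $p_0+\dots+p_T+p_*=1$. Finally, put $\eta_{0,i}:=\sigma^{i-1}$, and $\eta_{h,i}:=\ee^{-1}\sigma^{i-h-1}$ for $1\le h<i$. By induction, $o_i=\sum_{h<i}p_h\eta_{h,i}$. All these numbers are at least $L^{-O(1)}$.

The number $p_i$ will be the density of layer $i$. The number $\eta_{h,i}$ will be the chance that a node of layer $h$ is still unmatched when round $i$ starts.

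\para{Batches.} The stage first calls \textsc{Mix}. It then picks $k(k-1)$ disjoint \emph{batches} of $D:=\lfloor\kappa q/k^2\rfloor$ live colors each, uniformly at random. These $q':=k(k-1)D\in[\kappa q/2,\kappa q]$ colors are the ones it retires. We index the batches by the pairs $(\alpha,\beta)\in\mathbb F_k^2$ with $\alpha\ne0$.

Each node $v$ of a piece draws a uniform \emph{label} $\ell_v\in\mathbb F_k$. Its \emph{value} in batch $(\alpha,\beta)$ is $\alpha\ell_v+\beta$. Within any fixed batch, the values are independent and uniform.

\para{Layers.} A node of low degree should take part in few batches. Let $\theta_v:=y_v/(qa_v)$, and define
$$t_v:=\begin{cases}k&\text{if $v$ is full,}\\ \lfloor k\theta_v\rfloor+2&\text{if $v\in W^+$ is flexible,}\\ \lfloor k\theta_v\rfloor&\text{if $v\in W^-$ is flexible.}\end{cases}$$
A flexible node has $\theta_v\approx d_v/(q_0-\deg_X(v))\le1-L^{-5}/2$, so $t_v\le k$. By (I1) and (I2), every node has $a_vt_v/k\approx z_v$.

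Fix disjoint intervals $I_v(i)\subseteq\mathbb F_k$ for $i\in\{0,\dots,T,*\}$, of total size $t_v$, with $|I_v(i)|\approx p_it_v$. In a given batch, $v$ lies in \emph{layer} $i$ if its value is in $I_v(i)$. It is \emph{active} if it lies in some layer. For a color $c$ of the batch, let $\hat S_c$ be the set of active nodes with $\xi_c(v)=1$.

\begin{lem}\label{lem:spread}
Let $c$ be a color of a given batch. Let the symmetric matrices $\Phi_v$ and the sets $I_v\subseteq\mathbb F_k$, for $v$ in one piece, be fixed before the stage. Let $\chi_v$ indicate that the value of $v$ lies in $I_v$. Then w.h.p.
$$\Big\|\sum_v\big(\xi_c(v)\chi_v-a_v|I_v|/k\big)\Phi_v\Big\|\le2L^2\Big\|\sum_v\Phi_v^2\Big\|^{1/2}.$$
\end{lem}

\begin{proof}
The batches and labels are independent of \textsc{Mix}. Condition on them, and apply Lemma~\ref{lem:mix}(c) to the matrices $\chi_v\Phi_v$. Then apply Proposition~\ref{prop:freedman} to the independent sum $\sum_va_v(\chi_v-|I_v|/k)\Phi_v$.
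\end{proof}

\subsection{Fixing Balance and Parity}

For each color $c$ of the stage in turn, and each piece $W$, we \emph{skip} a few nodes of $\hat S_c\cap W$. If $W$ is bipartite, we skip nodes from the side with more members in $\hat S_c$, until the two counts are equal. Otherwise we skip one node if $|\hat S_c\cap W|$ is odd.

The skipped nodes are chosen uniformly among the \emph{eligible} nodes of $\hat S_c$ on the relevant side. In a loose piece, the flexible nodes are eligible. In a tight piece, a node is eligible if it has never been skipped, in this stage or an earlier one. Let $S_c$ be what remains of $\hat S_c$, and let $S_c^i$ be its part in layer $i$.

\begin{lem}\label{lem:skip}
W.h.p., the number of nodes to be skipped is always at most a negligible fraction of the number of eligible nodes.
\end{lem}

\begin{proof}
\emph{Loose pieces.} Let $W$ have $f\ge k^3$ flexible nodes. By Lemma~\ref{lem:spread}, at least $f/L^{32}$ of them lie in $\hat S_c\cap W^+$. This suffices if $W$ is not bipartite.

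Suppose that $W$ is bipartite, and let $\mathrm{sgn}(v):=\pm1$ for $v\in W^\pm$. We have $\sum_v\mathrm{sgn}(v)y_v=0$, and full nodes have $a_v=y_v/q$ by (I2). We apply Lemma~\ref{lem:mix}(b) to the full nodes and Lemma~\ref{lem:spread} to the flexible ones, and get
$$|\hat S_c\cap W^+|-|\hat S_c\cap W^-|=\sum_{\text{flexible }v}\mathrm{sgn}(v)\,a_v(t_v/k-\theta_v)\ \pm\ 3L^2\sqrt f.$$
Each term of the sum lies in $[0,2/k]$, and is at least $1/(30k)$ for $v\in W^+$. Since $\sqrt f\le f/k^{3/2}$, the difference lies in $[0,3f/k]$. So the surplus is on the side $W^+$, and it is negligible compared with $f/L^{32}$.

\emph{Tight pieces.} In the bipartite case nothing is skipped, by Lemma~\ref{lem:mix}(a). Consider the general case. All nodes of $W$ are active. By (P4), (I1) and Lemma~\ref{lem:spread}, we have $|W\setminus\hat S_c|\le2|W|/L^2$.

Suppose that $W$ is not bipartite. It is a simple graph, so $|W|\ge(1-L^{-2})\Delta$. Over all stages we skip at most one node per retired color, and hence at most $q_0-\Delta/L\le(1-\frac1{2L})|W|$ nodes. So at least $|W|/(4L)$ nodes are always eligible.

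Suppose that $W$ is bipartite. Then $|W|\ge2(1-L^{-2})\Delta$, and by (P4) its sides differ in size by at most $|W|/L^2$. Initially each node misses $d_v+1$ colors in $X$, so $\bar b(W)=(|W^+|-|W^-|)/q_0$.

Each stage retires a uniformly random set of live colors. By Lemma~\ref{lem:mix}(b) and Proposition~\ref{prop:perm}, this changes $\bar b(W)$ by a negligible amount. Hence $|\bar b(W)|\le|W|/(L^2q_0)+\nu$ throughout. For a single color we skip $|b_c(W)|\le|\bar b(W)|+O(L)\le\nu|W|$ nodes.

The numbers $b_c(W)-\bar b(W)$ sum to zero over $Q$, and their mean square is at most $2.1$. So their positive parts, and likewise their negative parts, have average at most $\sqrt{2.1}/2<0.725$. By Proposition~\ref{prop:perm}, the stage skips at most $(0.73+|\bar b(W)|)q'$ nodes on each side. Over all stages this is at most $0.74q_0+|W|/L^2\le0.38|W|$. Thus at least $|W|/10$ nodes are always eligible on each side.
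\end{proof}

It follows that w.h.p.\ every node is skipped for at most $\nu\Delta$ colors, and has at most $\nu\Delta$ skipped neighbors in each color. Apply Lemma~\ref{lem:spread} with $I_v=I_v(i)$ and $\Phi_v=\one[v\in N_F(u)]/z_v$, and use (\ref{eq:deg}). We get that w.h.p., for all colors $c$, layers $i$, nodes $u$ of pieces and $F\in\{H,R\}$,
\begin{equation}\label{eq:layer}
\sum_{v\in N_F(u)\cap S_c^i}1/z_v\approx p_i\tau_Fd_u.
\end{equation}
Our remaining task is to find edge-disjoint perfect matchings of the sets $S_c$ in $H\cup R$.

\subsection{Offering Edges to Colors}

Each batch builds its matchings in $T+2$ \emph{steps}. These are rounds $1,\dots,T$, then a cover step, and then a closing step. A step consists of \emph{jobs} $(h,i)$, which offer edges from layer $h$ to layer $i$. Each job has a graph $F$ and two parameters $\eta$ and $\lambda$.
\begin{center}
\begin{tabular}{l|l|c|c|c}
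Step & Jobs & $F$ & $\eta$ & $\lambda$\\\hline
Round $i$ & $(h,i)$ for $0\le h<i$ & $H$ & $\eta_{h,i}$ & $1$\\
Cover step & $(h,*)$ for $0\le h\le T$ & $R$ & $\eta_{h,T+1}$ & $L^2$\\
Closing step & $(*,*)$ & $R$ & $1$ & $K$
\end{tabular}
\end{center}
Each edge of $F\in\{H,R\}$ independently draws at most one \emph{ticket}. A ticket consists of an orientation $u\to v$ and a job $(h,i)$ of $F$, and is drawn with probability
$$\pi:=\frac{2\lambda p_h\eta\,k^2D}{\tau_Fq_0a_ua_v}.$$
For an edge of $H$, these probabilities sum to at most $4\cdot900\cdot2\kappa\sum_io_i<1$. For an edge of $R$, they sum to $O(L^2)\cdot(L^2o_{T+1}+Kp_*)=O(\phi/L^2)$.

An edge with a ticket picks a uniform element of $I_u(h)$, a uniform element of $I_v(i)$, and a uniform \emph{slot} in $\{1,\dots,\lceil2\eta D\rceil\}$. If the two elements differ and $\ell_u\ne\ell_v$, then there is exactly one batch in which these elements are the values of $u$ and $v$. We send the edge to that batch. Otherwise the edge is not used in this stage. With a table of inverses in $\mathbb F_k$ and an alias table for the jobs, all this takes $O(1)$ time per edge.

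When a step starts, each node $u$ has an array $U(u)$. It lists the colors $c$ of the batch for which $u$ lies in $S_c$ and is still unmatched. An edge $u\to v$ sent to this batch for this step is a \emph{$c$-candidate} if its slot in $U(u)$ holds $c$, and $v$ is an unmatched node of $S_c$. Only $c$-candidates will get color $c$. An edge is a candidate for at most one color, so the matchings are edge-disjoint.

We analyze each batch separately, conditioned on everything that precedes the tickets. We go through the steps in order, and within a step we reveal the candidates one color at a time. Call an edge \emph{spent} if its endpoints have equal labels, or if it has already been revealed as a candidate in this batch.

\begin{lem}\label{lem:cand}
W.h.p., every node always has at most $\nu\Delta$ spent edges. Suppose that $|U(u)|\le2\eta D$ for every job $(h,i)$ of the current step and every $u$ in layer $h$. Then, conditioned on everything revealed before color $c$, the edges become $c$-candidates independently. An unspent edge of $F$ between unmatched nodes $u\in S_c^h$ and $v\in S_c^i$ does so, with orientation $u\to v$, with probability
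\begin{equation}\label{eq:cand}
\approx\frac{\lambda}{\tau_Fq_0\,p_i\,z_uz_v}.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\ell_u\ne\ell_v$. The edge is sent to this batch with this orientation and a given slot with probability $\pi/(|I_u(h)|\,|I_v(i)|\,\lceil2\eta D\rceil)$. Since $a_vt_v/k\approx z_v$, this is (\ref{eq:cand}), which is at most $L^{O(1)}/\Delta$. Summing over the slots, the edge is sent to this batch with probability at most $L^{O(1)}/k^2$, which is negligible. Two labels agree with probability $1/k$. Chernoff bounds give the first claim.

In this batch an edge can serve only one step, which is determined by the layers of its endpoints. So all we have learned about an unspent edge is that it avoided certain slots of this batch. These have negligible total probability, and such conditioning keeps different edges independent.
\end{proof}

By the first claim, spent edges change each of the sums below by only a negligible amount.

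\subsection{The Nibble Rounds}

Let $O_c^i$ be the set of nodes of $S_c$ in layers $0,\dots,i-1$ that are unmatched in color $c$ after round $i-1$. In round $i$, a node of $O_c^i$ \emph{proposes} if it has exactly one $c$-candidate, and it proposes along that edge. Each node of $S_c^i$ that receives proposals accepts one of them uniformly at random. Accepted edges get color $c$.

\begin{lem}\label{lem:nibble}
W.h.p., the following holds for $i=1,\dots,T+1$, with negligible errors $\epsilon_i$.
\begin{enumerate}
\item[(i)] $\sum_{u\in N_F(v)\cap O_c^i}1/z_u=(1\pm\epsilon_i)\,o_i\tau_Fd_v$ for all colors $c$, nodes $v$ of pieces and $F\in\{H,R\}$.
\item[(ii)] After round $i-1$, every node $u$ of a layer $h<i$ has $|U(u)|\le(1+\epsilon_i)\eta_{h,i}D$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i=1$ this follows from (\ref{eq:layer}). We show that we can take $\epsilon_{i+1}=O(\epsilon)$, where $\epsilon:=\epsilon_i+\nu$. The hidden constant is absolute, and $\nu$ is the same in all rounds. The final error is then $2^{O(T)}\nu=L^{O(1)}\nu$, which is negligible.

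\emph{Probabilities.} Fix a color $c$ in round $i$, and condition on the past. For $u\in O_c^i$ and $v\in S_c^i$, let $w_{uv}$ be the probability that $uv$ is a $c$-candidate. Each $w_{uv}$ is negligible. By (\ref{eq:layer}), (\ref{eq:cand}) and (i),
$$\sum_vw_{uv}\approx1\qquad\text{and}\qquad\sum_uw_{uv}=(1\pm O(\epsilon))\,o_i/p_i=(1\pm O(\epsilon))\,\ee.$$
So $u$ proposes to $v$ with probability $\approx w_{uv}/\ee$, and different nodes $u$ act independently.

By Proposition~\ref{prop:lecam}, the number of proposals to $v$ is within total variation distance $O(\epsilon)$ of a Poisson variable $Z$ of mean $1$. This stays true if we leave out any one proposer. Hence $v$ remains unmatched with probability $\ee^{-1}\pm O(\epsilon)$. A proposal is accepted with probability $\mathbb E[1/(1+Z)]\pm O(\epsilon)=1-\ee^{-1}\pm O(\epsilon)$. So $u$ remains unmatched with probability $\sigma\pm O(\epsilon)$.

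These bounds hold conditioned on the outcomes of the earlier colors. Applying Proposition~\ref{prop:freedman} across the $D$ colors gives (ii) for $i+1$, because the deviation $O(\sqrt{DL})$ is negligible relative to $\eta_{h,i+1}D$.

\emph{Concentration.} Let $\Psi$ be the sum in (i) for $i+1$. We have $\sigma o_i+p_i/\ee=o_{i+1}$, so $\mathbb E\Psi=(1\pm O(\epsilon))\,o_{i+1}\tau_Fd_v$.

Model acceptance by giving each node of $O_c^i$ an independent random rank, and letting the best rank win. Then $\Psi$ is a function of independent (proposal, rank) pairs. Changing one pair changes the status of $O(1)$ nodes, so it changes $\Psi$ by at most $L^{O(1)}$.

First expose the pairs of the at most $\Delta$ nodes in $N_F(v)\cap O_c^i$. Let $Y$ consist of their targets together with $N_F(v)\cap S_c^i$, so that $|Y|\le\Delta$. Then expose the other pairs one at a time. For such a node $u$, all outcomes in which $u$ does not propose to $Y$ give the same value of $\Psi$. Its step in the Doob martingale thus has variance at most $L^{O(1)}\Pr[u\text{ proposes to }Y]$. These probabilities sum to $O(|Y|)$, so the total variance is at most $L^{O(1)}\Delta$. By Proposition~\ref{prop:freedman}, w.h.p.\ $\Psi=\mathbb E\Psi\pm L^{O(1)}\sqrt\Delta$. This gives (i) for $i+1$.
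\end{proof}

\subsection{Absorbing the Leftover}

We complete the matchings with the Hopcroft--Karp algorithm~\cite{HK}. Each of its phases takes linear time and increases the length of the shortest augmenting path. We need two facts from linear algebra.

\begin{lem}\label{lem:spec}
Let $A$ be symmetric. Let $D_1,D_2$ be nonnegative diagonal matrices of norm $L^{O(1)}$ with $\|A(D_1-I)A\|,\|A(D_2-I)A\|\le\nu$. Then $s_j(D_1^{1/2}AD_2^{1/2})=s_j(A)\pm\nu$ for all $j$.
\end{lem}

\begin{proof}
The squared singular values are the eigenvalues of $D_1^{1/2}AD_2AD_1^{1/2}$. This matrix is within $\nu$ of $D_1^{1/2}A^2D_1^{1/2}$ in norm. The latter has the same eigenvalues as $AD_1A$, which is within $\nu$ of $A^2$. Now apply Weyl's inequality, and note that the square root of a negligible quantity is negligible.
\end{proof}

\begin{lem}\label{lem:pm}
Let $B$ be the biadjacency matrix of a bipartite graph with $N$ nodes on each side, where $2\le N\le n$. Suppose that all degrees are $(1\pm\phi/100)K'$, and that $s_2(B)\le(1-\phi/2)K'$. Then every matching that is not perfect has an augmenting path of length $O(L/\phi)$.
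\end{lem}

\begin{proof}
Let $\delta:=\phi/100$ and $\Pi:=BB^\top/K'^2$. The row sums of $\Pi$ lie in $[1-2\delta,1+3\delta]$, and its second eigenvalue is at most $1-\phi/2$. So the Laplacian $\mathrm{diag}(\Pi\one)-\Pi$ has second smallest eigenvalue at least $\phi/2-2\delta$. For a nonempty set $Y$ of at most $N/2$ nodes on one side, this gives $\one_Y^\top\Pi\one_Y\le(1-\phi/4+4\delta)|Y|$. By Cauchy--Schwarz, the number of neighbors of $Y$ is at least
$$\frac{(1-\delta)^2|Y|^2}{\one_Y^\top\Pi\one_Y}\ge(1+\phi/8)|Y|.$$
The same holds on the other side.

Grow alternating paths from an unmatched node on each side. Within $O(L/\phi)$ steps, each search either finds an augmenting path or reaches more than half of its own side. A set with more than $N/2$ nodes has more than $N/2$ neighbors. So an edge joins the two reached sets, which yields the augmenting path.
\end{proof}

Fix a color $c$. By Lemma~\ref{lem:nibble}(ii), Lemma~\ref{lem:cand} applies to the cover step. It applies to the closing step because $|U(u)|\le D$.

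\para{The cover step.} By (\ref{eq:layer}) and (\ref{eq:cand}), a node of $O_c^{T+1}$ has $\approx L^2$ candidates in expectation, and so at least $L^2/2$ w.h.p. By Lemma~\ref{lem:nibble}(i), a node of $S_c^*$ has $\approx L^2o_{T+1}/p_*\le\phi/L$ candidates in expectation, and so $O(L)$ w.h.p. Every subset of $O_c^{T+1}$ therefore expands by a factor of at least $2$ in the candidate graph. So $O(L)$ phases of Hopcroft--Karp match all of $O_c^{T+1}$ into $S_c^*$.

\para{The closing step.} Fix a piece $W$, and let $Y\subseteq S_c^*\cap W$ be its set of nodes of $S_c$ that are still unmatched. All edges matched so far lie inside pieces. So if $W$ is bipartite, the sets $Y^\pm:=Y\cap W^\pm$ have equal size. Otherwise $|Y|$ is even, and we split $Y$ uniformly at random into halves $Y^+$ and $Y^-$.

\begin{lem}\label{lem:close}
W.h.p., the $c$-candidates of the closing step between $Y^+$ and $Y^-$ form a graph that satisfies the hypotheses of Lemma~\ref{lem:pm}.
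\end{lem}

\begin{proof}
Let $M$ be the matrix of (P3). Let $M_R$ have entries $1/(\tau_R\sqrt{d_ud_v})$ on the edges of $R$ in $W$. By Proposition~\ref{prop:freedman}, $\|M_R-M\|\le\nu$ w.h.p.

Let $m_v$ be the column of $M_R$ at $v$, and let $\Phi_v:=m_vm_v^\top$. Then $\sum_v\Phi_v=M_R^2$. Since $\|m_v\|_2^2\le L^{O(1)}/\Delta$, we have $\|\sum_v\Phi_v^2\|\le\nu$. Let $D_1$ be diagonal, with entry $1/(p_*z_v)$ at the nodes of $\hat S_c$ in layer $*$, and $0$ elsewhere. Lemma~\ref{lem:spread}, applied to the matrices $\Phi_v/(p_*z_v)$, gives $\|M_R(D_1-I)M_R\|\le\nu$.

Let $P:=D_1^{1/2}M_RD_1^{1/2}$. By Lemma~\ref{lem:spec}, its singular values are within $\nu$ of those of $M$. Its nonzero entries are $P_{uv}=1/(\tau_Rq_0p_*z_uz_v)$.

Let $P_Y$ be the principal submatrix of $P$ on $Y$. Its singular values are at most those of $P$. By (\ref{eq:layer}), the row sums of $P$ within $S_c^*$ are $\approx1$. In the cover step, the nodes of $S_c^*$ received candidates independently, each with probability at most $2\phi/L$. The entries of $P$ are negligible, so w.h.p.\ the row sums of $P_Y$ are $1\pm4\phi/L$.

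We now define a matrix $\bar B$ on $Y^+\times Y^-$, with row and column sums $1\pm5\phi/L$ and with $s_2(\bar B)\le1-\phi+\nu$.
\begin{itemize}
\item If $W$ is bipartite, let $\bar B:=P[Y^+,Y^-]$. Then $s_2(\bar B)=s_3(P_Y)$, and (P3) applies.
\item Otherwise let $\bar B:=2P[Y^+,Y^-]$, and let $\Sigma$ be diagonal with entries $\pm1$ on $Y^\pm$. The columns of $P_Y$ have negligible norm. If the signs were independent, Proposition~\ref{prop:freedman} would therefore give $\|P_Y\Sigma P_Y\|\le\nu$ and $\|P_Y\Sigma\one\|_\infty\le\nu$ w.h.p. Independent signs split $Y$ evenly with probability at least $1/n$, so both bounds also hold w.h.p.\ for our split. The second bound gives the row and column sums. The first lets us apply Lemma~\ref{lem:spec} with the diagonal matrices $I+\Sigma$ and $I-\Sigma$. This gives $s_2(\bar B)\le s_2(P_Y)+\nu$, and (P3) applies.
\end{itemize}

Let $K':=2K$ in the first case, and $K':=K$ in the second. Let $B$ be the biadjacency matrix of the candidates. By Lemma~\ref{lem:cand}, its entries are independent. Counting both orientations, they have means $\approx K'\bar B_{uv}$, except on spent edges. So $\mathbb EB-K'\bar B$ has absolute row and column sums at most $\nu K'$, and hence norm at most $\nu K'$. By Proposition~\ref{prop:freedman}, both $\|B-\mathbb EB\|$ and the deviations of the degrees are w.h.p.\ $O(\sqrt{KL})=O(K\phi/\sqrt L)$. The lemma follows.
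\end{proof}

So $O(L/\phi)$ phases of Hopcroft--Karp match $Y$ perfectly. Color $c$ now forms a perfect matching of $S_c$.

\subsection{Proof of Lemma~\ref{lem:stage}}

\para{Correctness.} The nodes of $S_c$ miss $c$ in $X$, so the coloring stays proper. A full node is always active. For each retired color, its count $x_v+y_v$ therefore drops by one, unless the node is skipped. In a loose piece this count starts at $q_0$, and full nodes are never skipped. In a tight piece it starts at $\Delta$. There, a node is never skipped when $q_0=\Delta$, and is skipped at most once when $q_0=\Delta+1$. This proves (I2).

The live edges at a node have distinct colors, and a uniformly random set of $q'$ colors is retired. Proposition~\ref{prop:perm} gives the claims about $x_v$ in (I1). A node $v$ of a piece is active in exactly $t_v(k-1)$ batches, whose colors form a uniformly random subset of $Q$ of size $q't_v/k$. So it lies in $q'a_vt_v/k\pm\nu\Delta\approx q'z_v$ of the sets $S_c$, and $y_v$ drops by this amount. Each stage adds an error of $\nu\Delta$ and multiplies the previous error by $O(1)$. The error therefore stays negligible over $O(\log L)$ stages. This proves (I1).

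\para{Running time.} \textsc{Mix} and the choice of batches take $O(q+m/L^2)$ time. For each node, and each batch in which it is active, we keep $O(1)$ arrays of length $D$. They record membership in $S_c$, the matching status, the candidates and the proposals. Their total size is $O(\sum_vt_vkD)=O(q\sum_vz_v)=O(mq/\Delta)$, and skipping takes time proportional to this size. There is also an overhead of $O(k^2T)$ per node of a piece, which is $\nu m$ in total.

Drawing the tickets, and bucketing them by batch and step, takes $O(|H|+|R|)=O(mq/\Delta)$ time. A round takes time proportional to its number of tickets plus the lengths of the arrays $U(u)$ in the layers involved. By Lemma~\ref{lem:nibble}(ii), these lengths sum to $O(D)$ per active node over all rounds.

Finally, w.h.p.\ only $O(m\phi/L^4)$ edges of $R$ draw a ticket. The graphs given to Hopcroft--Karp are edge-disjoint and consist of such edges. So all these calls together take $O(m\phi/L^4)\cdot O(L/\phi)=O(m/L^3)$ time. \qed

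\section{Concentration of Measure}\label{app:conc}

\begin{prop}[Matrix Freedman inequality~\cite{Tro}]\label{prop:freedman}
Consider a martingale of symmetric $d\times d$ matrices that starts at $0$. Suppose that its increments $Z_j$ satisfy $\|Z_j\|\le\rho$ and $\|\sum_j\mathbb E[Z_j^2\mid\text{past}]\|\le V$. Then
$$\Pr\Big[\Big\|\sum_jZ_j\Big\|\ge t\Big]\le2d\exp\Big(-\frac{t^2/2}{V+\rho t/3}\Big).$$
In particular, for $d\le\mathrm{poly}(n)$ the norm is $O(\sqrt{VL}+\rho L)$ w.h.p.
\end{prop}

The case $d=1$ contains the Chernoff and Azuma bounds that we use. When the hypotheses hold only until some bad event occurs, we apply the inequality to the martingale stopped at that event.

\begin{prop}[\cite{Hoe,McD}]\label{prop:perm}
The Chernoff--Hoeffding bounds remain valid for sampling without replacement. Moreover, suppose that a function of a uniformly random permutation of $N$ items changes by at most $\rho$ under any transposition. Then w.h.p.\ it is within $O(\rho\sqrt{NL})$ of its mean.
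\end{prop}

\begin{prop}[\cite{LeC}]\label{prop:lecam}
A sum of independent indicator variables with means $\pi_j$ is within total variation distance $\sum_j\pi_j^2$ of a Poisson variable with mean $\sum_j\pi_j$.
\end{prop}

\end{document}
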